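# Polynomial-size sketches for every tensor network

Claude

*Autonomous unpublished manuscript*

**Abstract.** The contraction of a tensor network with $t$ edges can be estimated, to within $\varepsilon$ times the product of the Frobenius norms, from a linear sketch of each tensor. The best known sketch size for general networks was $O(3^t/\varepsilon^2)$, with a polynomial bound for acyclic networks. We give sketches of size $\mathrm{poly}(t)/\varepsilon^2$ for every network, with fast updates and polynomial-time decoding. This removes the exponential dependence on the query from sketch-based join size estimation. Our decoder is nonlinear, and we show that this is necessary: every multilinear decoder with the same mean-square guarantee needs sketches of size exponential in the average degree.

## 1. Introduction

Let $G$ be a simple graph on $[p]$ without isolated vertices. It has edge set $E$ of size $t$, degrees $d_v$, and maximum degree $d$. Thus $p\le 2t$ and $d\le t$. Vertex $v$ holds a real tensor $X_v$ with one mode of size $n$ for each edge in its set $\partial v$ of incident edges. Put
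$$F(X)=\sum_{i\in[n]^E}\ \prod_v X_v(i_{\partial v}),\qquad \nu(X)=\prod_v\|X_v\|.$$
Throughout, $\|\cdot\|$ is the Frobenius norm.

A *linear sketch of size $m$* consists of random linear maps $\Lambda_v$, each with at most $m$ rows, and a decoder. The maps are drawn jointly, independently of the input. The decoder sees the random seed and the vectors $\Lambda_vX_v$, and outputs an estimate $\hat F$. Such a sketch can be maintained in one pass under insertions and deletions in any order. The goal is error $\varepsilon\nu(X)$ with $m$ independent of $n$.

### Previous results

- For one edge, size $O(1/\varepsilon^2)$ is due to Alon, Gibbons, Matias and Szegedy [1].
- Dobra, Garofalakis, Gehrke and Rastogi [2] treated acyclic joins, with size exponential in $t$. Heddes, Nunes, Givargis and Nicolau [3] obtained fast updates at size $O(3^t/\varepsilon^2)$.
- The state of the art is a later paper of the same four authors [4]. It gives size $O(3^t/\varepsilon^2)$ for all networks. For acyclic networks it gives a polynomial bound: space $O(t/\varepsilon^2)$ per tensor when the tensors are read from the leaves to the root. It also gives an exponential variance lower bound for the particular estimator of [3].

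Hashing each edge separately gives size $O(t)^d/\varepsilon^2$ (see Lemma 5), which is exponential in the degree. We know of no earlier polynomial bound for general networks, even with unlimited decoding time.

### New results

**Theorem 1.** For every $G$, every $n$ and every $0<\varepsilon\le 1/2$, there is a linear sketch such that
$$\mathbb E\,(\hat F-F(X))^2\le\varepsilon^2\nu(X)^2\quad\text{for all }X,$$
with the following costs.

1. The size is $O(d^3t^7L^2/\varepsilon^2)$, where $L\le\min\{\log_2(6/\varepsilon),\ d\log_2(4t)\}$. In particular, the size is $\mathrm{poly}(t)/\varepsilon^2$.
2. The maps $\Lambda_v$ have entries in $\{0,\pm1\}$. An update takes $O(d^2\log^2(1/\varepsilon))$ hash evaluations and word operations. The seed has $O(td\log^2(1/\varepsilon)\log(nt/\varepsilon))$ bits.
3. Decoding takes $\mathrm{poly}(t)/\varepsilon^4$ operations in exact real arithmetic, including square roots and random sampling.

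Call a sketch *multilinear* if, for each outcome of the randomness, $\hat F$ is a multilinear function of $\Lambda_1X_1,\dots,\Lambda_pX_p$. The estimators of [1–4], before medians are taken, are all multilinear. No estimator of this kind can achieve Theorem 1.

**Theorem 2.** There is an absolute constant $c>0$ with the following property. For every $G$ and $n\ge2$, a multilinear sketch with $\mathbb E(\hat F-F(X))^2\le\nu(X)^2/4$ for all $X$ has size at least $\frac1{24}\exp(ct/p)$.

On the complete graph, multilinear decoders therefore need size $2^{\Omega(p)}$, while nonlinear decoders need only $\mathrm{poly}(p)$. The factor $\varepsilon^{-2}$ and some polynomial dependence on $t$ are necessary for every decoder.

**Theorem 3.** Suppose $G$ has a matching of size $\mu$, $\varepsilon\le1/4$, and $n$ is sufficiently large. Any linear sketch that has error at most $\varepsilon\nu(X)$ with probability $2/3$ on every input has at least $\mu^2/(50\varepsilon^2)$ rows in total.

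The exponents in Theorem 1 are not optimized, and the best polynomial in $t$ remains open.

### Consequences of Theorem 1

*High probability.* The median of $O(\log(1/\delta))$ copies, each run with accuracy $\varepsilon/2$, gives the $(\varepsilon,\delta)$ guarantee of [4].

*Joins.* Take any connected natural join of $p\ge2$ relations. As in [4], route each attribute along a path through the relations that contain it, and merge parallel edges. The join size is then $F(X)$ for a simple graph with $t\le\binom p2$. Moreover, $\|X_v\|^2$ is the self-join size of relation $v$ on its join attributes. So $\mathrm{poly}(p)/\varepsilon^2$ counters suffice for every such query, cyclic or not.

*Uncontracted modes.* Sketch all slices of a tensor along its uncontracted modes with the same map. Summing Theorem 1 over the output entries bounds the expected squared Frobenius error by $\varepsilon^2\nu(X)^2$. The size for a tensor is multiplied by its number of slices.

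### Approach and credits

We first hash every edge to dimension $O(t)$. From a sketch of each hashed tensor $X_v$ we recover a tensor train $H_v$ of rank $k$. It need not be close to $X_v$ in Frobenius norm. However, $X_v-H_v$ is a sum of pieces that each act as a small operator across some cut of the modes. The main structural fact is that any two such pieces can be exploited at once, in any network.

Consequently, the first-order expansion of $F$ at $H$ has error $\mathrm{poly}(t)/k$. We evaluate this expansion by importance sampling, using sketches of size $\mathrm{poly}(t)k^2$. A telescoping sum over $k$ then averages out the noise from hashing the edges.

Several tools are borrowed:

- The chain sketch is a path-shaped version of the recursive sketch of Ahle et al. [5]. See [6] for related embeddings.
- The recovery sweep follows TT-SVD and its streaming versions [7, 8]. Bakshi et al. [9] use such a sweep to preserve overlaps with low-entanglement states.
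- The sampler is a form of length-squared sampling [10].
- The first-order correction is the one-step estimator of semiparametric statistics.
- The telescoping is multilevel Monte Carlo [11], recently applied to streaming norm estimation in [12].
- The fast updates adapt Pagh's Fourier trick [13].

We prove all the statements about these tools that we need.

## 2. Hashing

Contracting any subset of the edges of a network gives a tensor of norm at most $\nu(X)$. To see this, absorb the vertices one at a time and use $\|AB\|\le\|A\|\|B\|$. In particular, $|F(X)|\le\nu(X)$.

A *CountSketch* $C$ with $m$ rows maps $e_i$ to $\sigma(i)e_{h(i)}$. The bucket function $h$ is pairwise independent. The sign function $\sigma$ is 4-wise independent and is independent of $h$. The matrix $K=C^{\mathsf T}C$ satisfies $\mathbb E[K\mid h]=I$ and
$$\mathbb E[K_{ij}K_{i'j'}]=\delta_{ij}\delta_{i'j'}+\frac{1-\delta_{ij}}m\,(\delta_{ii'}\delta_{jj'}+\delta_{ij'}\delta_{ji'}).\tag{1}$$
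For matrices $A,B$ of the same shape, it follows that $\langle CA,CB\rangle$ has mean $\langle A,B\rangle$, and
$$\operatorname{Var}\langle CA,CB\rangle\le\tfrac2m\|A\|^2\|B\|^2,\qquad \mathbb E\|CA\|^2\|CB\|^2\le(1+\tfrac2m)\|A\|^2\|B\|^2.\tag{2}$$
Indeed, (1) bounds the variance by $\frac2m\|AB^{\mathsf T}\|^2$. The second inequality follows from the first by applying Cauchy–Schwarz to the covariance of $\|CA\|^2$ and $\|CB\|^2$.

A *chain sketch* of width $m$ maps a tensor to $\mathbb R^m$ in stages. It first applies a CountSketch with $m$ rows to the first mode. Each later stage merges the current mode of size $m$ with the next mode, and applies a fresh CountSketch with $m$ rows to the merged mode.

**Lemma 4.** Let $R$ be a chain sketch of width $m\ge2d$ on at most $d$ modes. Then $\mathbb E R^{\mathsf T}R=I$, and for all $x,y$,
$$\operatorname{Var}\langle Rx,Ry\rangle\le\tfrac{4d}m\|x\|^2\|y\|^2,\qquad \mathbb E\|Rx\|^2\|Ry\|^2\le(1+\tfrac{4d}m)\|x\|^2\|y\|^2.$$

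*Proof.* Take unit $x,y$. By (2), the expected product of the squared norms after $j$ stages is at most $(1+2/m)^j$. The inner products after successive stages form a martingale, whose $j$th increment has variance at most $\frac2m(1+2/m)^{j-1}$. These variances sum to at most $(1+2/m)^d-1\le4d/m$. ∎

From now on, $b$ is the power of two in $[2t,4t)$.

**Lemma 5.** For each edge $f$, apply an independent CountSketch $C_f$ with $b$ rows at both ends of $f$. Call the resulting network $X'$. Then
$$\mathbb E[F(X')\mid\text{bucket functions}]=F(X),\qquad \mathbb E\,\nu(X')^2\le\mathrm e\,\nu(X)^2.$$

*Proof.* The value $F(X')$ is obtained by inserting $K_f=C_f^{\mathsf T}C_f$ on each edge. This gives the first claim.

Let $x=\bigotimes_vX_v$, and let $\Phi=\sum_ie_i\otimes e_i$. Then $\nu(X')^2=\langle x,\bigotimes_f(K_f\otimes K_f)x\rangle$. By (1),
$$0\preceq\mathbb E[K_f\otimes K_f]\preceq I+\tfrac1b(\mathrm{SWAP}+\Phi\Phi^{\mathsf T})\preceq(1+\tfrac1b)I+\tfrac1b\Phi\Phi^{\mathsf T}.$$
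Expand the tensor product of these upper bounds. Choosing $\Phi\Phi^{\mathsf T}$ on a set of edges and $I$ elsewhere gives the squared norm of the contraction along that set, which is at most $\nu(X)^2$. The coefficients sum to $(1+2/b)^t\le\mathrm e$. ∎

## 3. Two facts about arbitrary networks

Order the modes at each vertex by increasing label of the neighbor. For a tensor $Y$ of order $q$ and $0\le i\le q$, let $Y^{\langle i\rangle}$ be the matrix with rows indexed by the first $i$ modes and columns indexed by the rest.

A random tensor $Y$ is **$\rho$-thin** if, for some fixed $i$,
$$\mathbb E\|Y^{\langle i\rangle}z\|^2\le\rho\|z\|^2\quad\text{for every fixed vector }z.$$

**Lemma 6.** Let $Y_1,\dots,Y_p$ be independent random tensors on $G$ with modes of size $b$. If $u\ne v$ and both $Y_u$ and $Y_v$ are $\rho$-thin, then
$$\|F(Y)\|_{L^2}\le b\rho\prod_{w\ne u,v}(\mathbb E\|Y_w\|^2)^{1/2}.$$

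*Proof.* If $uv$ is an edge, split $F(Y)$ into $b$ terms according to its index. Fixing an index preserves thinness, because it passes to a submatrix. So it suffices to prove the bound without the factor $b$ when $u,v$ are nonadjacent.

Place each vertex $w\ne u,v$ at the point $w$ on the real line. Place $u$ at a half-integer such that the neighbors to its right are exactly those belonging to its column modes. This is possible because of the order of the modes. Place $v$ in the same way, breaking a tie arbitrarily.

Contract the network from right to left. The state is a vector indexed by the edges that leave the processed set. It starts as the scalar $1$ and ends as $F(Y)$. Processing $w$ multiplies the state by $A_w\otimes I$, where $A_w$ is $Y_w$ viewed as a map from its right edges to its left edges. The matrix $A_w$ is independent of the current state. Hence the expected squared norm of the state is multiplied by at most $\|\mathbb EA_w^{\mathsf T}A_w\|_{\rm op}$. This is at most $\rho$ for $w\in\{u,v\}$, and at most $\mathbb E\|Y_w\|^2$ for every other $w$. ∎

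In the next lemma, each vertex has one additional *open* mode, possibly of size 1. Thus $Y_w(i_{\partial w})$ is a vector.

**Lemma 7.** For every such network there is a random rank-one tensor $\Xi$ with
$$\mathbb E\,\Xi=\sum_i\bigotimes_wY_w(i_{\partial w}),\qquad\mathbb E\|\Xi\|^2\le\prod_w\|Y_w\|^2.$$

*Proof.* Visit the vertices in decreasing order. At $w$, the indices $i_w^+$ on edges to larger neighbors are already chosen. Let $a_w(i_w^+)$ be the squared norm of the corresponding slice of $Y_w$. If it is zero, stop and output $0$. Otherwise choose the indices on the other edges at $w$ with probability $\|Y_w(i_{\partial w})\|^2/a_w(i_w^+)$.

If the process reaches a complete assignment $i$, and this has probability $P(i)$, output
$$\Xi=P(i)^{-1}\bigotimes_wY_w(i_{\partial w}).$$
Every nonzero term of the contraction has $P(i)>0$, so the mean is correct. Also,
$$\mathbb E\|\Xi\|^2=\sum_{i:P(i)>0}\prod_wa_w(i_w^+)\le\prod_w\sum_{i_w^+}a_w(i_w^+)=\prod_w\|Y_w\|^2,$$
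because each edge index occurs in exactly one $i_w^+$. ∎

If the tensors are stored in full, $O(\varepsilon^{-2})$ such samples already estimate $F$. A sketch cannot answer the conditional sampling queries for $X$. We will run the sampler on a substitute recovered from the sketch.

## 4. Recovery up to thin errors

A *tensor train of rank $k$* is a tensor $H\in(\mathbb R^b)^{\otimes q}$ given by matrices $G_1,\dots,G_q$, called cores, through
$$O_0=1,\qquad O_i=(O_{i-1}\otimes I_b)G_i\quad(i<q),\qquad H=(O_{q-1}\otimes I_b)G_q.$$
For $i<q$, we require $G_i$, and hence $O_i$, to have at most $k$ columns, and these columns are orthonormal. The last core is a vector.

**Lemma 8.** Let $q\le d$, $k\ge4d$ and $M=bk^2$. From $qM$ random linear measurements of $X\in(\mathbb R^b)^{\otimes q}$, one can compute in $O(d^2M^2)$ operations a tensor train $H$ of rank $k$ such that:

1. $\mathbb E\|H\|^2\le(1+4d/k)\|X\|^2$;
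2. $X-H$ is a sum of $q$ random tensors, each $(12d\|X\|^2/k)$-thin.

*Proof.* **Measurements.** For $i<q$, let $S_i$ be a chain sketch of width $k$ on the last $q-i$ modes. Let $S_q$ be the $1\times1$ identity. Put
$$B_i=X^{\langle i\rangle}S_i^{\mathsf T}.$$
View $B_i$ as a tensor with $i$ modes of size $b$ and, if $i<q$, one more mode of size $k$. Store $T_iB_i$, where $T_i$ is a chain sketch of width $M$. All these sketches are independent.

**Recovery.** Let $\tilde B_i=T_i^{\mathsf T}T_iB_i$, reshaped as a matrix like $B_i$. Write $P_W$ for the orthogonal projection onto $W$. Starting from $U_0=\mathbb R$, define
$$W_i=U_{i-1}\otimes\mathbb R^b,\qquad U_i=\text{column space of }P_{W_i}\tilde B_i,\qquad H=P_{W_q}\tilde B_q.$$
Then $U_i\subseteq W_i$, $\dim U_i\le k$ and $\dim W_i\le bk$. The space $W_i$ is independent of $(S_i,T_i)$. Nested orthonormal bases $O_i$ of the $U_i$ exhibit $H$ as a tensor train.

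**Norm.** We may assume $\|X\|=1$. Given $W_q$, the tensor $H$ has mean $P_{W_q}X$. By Lemma 4, each of its at most $bk$ coordinates in an orthonormal basis of $W_q$ has variance at most $4d/M$. This proves claim 1.

**Residual.** Define tensors $D_i$ by
$$D_i^{\langle i\rangle}=(P_{W_i}-P_{U_i})X^{\langle i\rangle}\quad(i<q),\qquad D_q=P_{W_q}(X-\tilde B_q).$$
Since $P_{W_1}=I$ and $P_{W_{i+1}}=P_{U_i}\otimes I_b$, their sum telescopes to $X-H$.

For $i<q$, the projection $P_{W_i}-P_{U_i}$ annihilates $\tilde B_i$. Hence, for every $i\le q$ and every fixed unit vector $z$,
$$\|D_i^{\langle i\rangle}z\|\le\big\|P_{W_i}\big(X^{\langle i\rangle}z-\tilde B_iS_iz\big)\big\|.$$
Write
$$X^{\langle i\rangle}z-\tilde B_iS_iz=X^{\langle i\rangle}(z-S_i^{\mathsf T}S_iz)+(B_i-\tilde B_i)S_iz.$$
The first term has expected squared norm at most $4d/k$, by Lemma 4 applied to each row.

Given $W_i$ and $S_i$, the second term has mean zero. Its coordinate along a unit vector $o\in W_i$ is $\langle B_i-\tilde B_i,\ o\otimes S_iz\rangle$, which has variance at most $(4d/M)\|B_i\|^2\|S_iz\|^2$. Applying Lemma 4 row by row again gives $\mathbb E\|B_i\|^2\|S_iz\|^2\le2$. Therefore
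$$\mathbb E\|D_i^{\langle i\rangle}z\|^2\le\frac{4d}k+bk\cdot\frac{4d}M\cdot2=\frac{12d}k.$$

**Time.** We never form $\tilde B_i$. The coordinates of $P_{W_i}\tilde B_i$ are the numbers
$$\langle T_iB_i,\ T_i(o\otimes e_a\otimes e_c)\rangle,$$
where $o$ is a column of $O_{i-1}$, $a\in[b]$ and $c\in[k]$. The factor $e_c$ is absent when $i=q$.

Pass $O_{i-1}$ through the first $i-1$ stages of $T_i$, one core at a time. This maintains a matrix of size at most $M\times k$ and costs $O(bk^2M)$ per stage. Each of the at most $bk^2$ coordinates then costs $O(M)$. For $i<q$, Gram–Schmidt gives $G_i$. For $i=q$, the coordinates are $G_q$. ∎

## 5. Estimating a network with small edges

**Proposition 9.** Suppose all modes have size $b$, and let $k\ge4dp$. There is a linear sketch of size $(d+1)bk^2$ whose output $Y$ satisfies
$$\|Y-F(X)\|_{L^2}\le\frac{50\,t^2bd}{k}\,\nu(X).$$
Decoding takes $\mathrm{poly}(t)k^4$ operations.

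*Proof.* Independently at each vertex, store the measurements of Lemma 8. Also store $R_vX_v$, where $R_v$ is an independent chain sketch of width $M=bk^2$.

The construction is homogeneous in each tensor and outputs zero if some tensor is zero. So assume $\|X_v\|=1$ for all $v$. Recover $H_v$, and put $D_v=X_v-H_v$. Since $\mathbb E\|H_v\|^2\le1+1/p$, any product of these expectations over distinct vertices is at most $\mathrm e$.

Let $\nabla_v$ be the contraction of all $H_w$ with $w\ne v$, leaving the edges at $v$ open. By multilinearity,
$$F(X)=F(H)+\sum_v\langle D_v,\nabla_v\rangle+\mathrm{Rem},\tag{3}$$
where $\mathrm{Rem}$ collects the terms in which at least two vertices carry $D$.

**The remainder.** Group these terms by the two smallest vertices $u<v$ that carry $D$. Each group sums to a single contraction. It has $D_u$ and $D_v$ at $u$ and $v$, has $H_w$ at the other vertices $w<v$, and has $X_w$ at the vertices $w>v$. Split $D_u$ and $D_v$ into thin pieces and apply Lemma 6:
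$$\|\mathrm{Rem}\|_{L^2}\le\sum_{u<v}d_ud_v\cdot b\cdot\frac{12d}k\cdot\sqrt{\mathrm e}\le\frac{40\,t^2bd}k.\tag{4}$$
Here we used $\sum_{u<v}d_ud_v\le2t^2$.

**The estimator.** Let $\bar\xi$ be the average of $k^2$ independent samples from Lemma 7 for the network $H$.

Because $G$ is simple, deleting $v$ leaves at most one open mode at each other vertex. So Lemma 7 also gives rank-one samples with mean $\nabla_v$. Let $\bar\Xi_v$ be the average of $k^2$ of them. It is independent of $(H_v,R_v)$, and
$$\mathbb E\|\bar\Xi_v\|^2\le\mathrm e,\qquad\mathbb E\|\bar\Xi_v-\nabla_v\|^2\le\mathrm e/k^2.$$
Output
$$Y=\bar\xi+\sum_v\Big(\langle R_vX_v,R_v\bar\Xi_v\rangle-\langle H_v,\bar\Xi_v\rangle\Big).$$
By (3),
$$Y-F(X)+\mathrm{Rem}=(\bar\xi-F(H))+\sum_v\langle(R_v^{\mathsf T}R_v-I)X_v,\bar\Xi_v\rangle+\sum_v\langle D_v,\bar\Xi_v-\nabla_v\rangle.$$
The first term has $L^2$ norm at most $\sqrt{\mathrm e}/k$. By Lemma 4, each term of the first sum has $L^2$ norm at most $\sqrt{4d\mathrm e/M}\le2\sqrt{\mathrm e}/k$. Since $\mathbb E\|D_v\|^2\le9$, each term of the second sum has $L^2$ norm at most $3\sqrt{\mathrm e}/k$. The total is at most
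$$(5p+1)\sqrt{\mathrm e}/k\le19t/k\le10t^2bd/k.$$
Together with (4), this proves the error bound.

**Time.** When the sampler reaches $H_w$, the indices already chosen form a suffix of its non-open modes. Sample the other non-open indices from right to left. Once all non-open indices after position $j$ are fixed, the slice of $H_w$ has the form $O_jg$, where $g$ has at most $k$ rows and at most $b$ columns. Its norm is $\|g\|$. Thus the conditional distribution of the next index, and the next $g$, can be computed in $O(b^2k^2)$ operations.

Applying $R_v$ to a rank-one tensor costs $O(dbM)$. Its inner product with $H_v$ costs $O(dbk^2)$. There are $(p+1)k^2$ samples in all, so the total cost is $\mathrm{poly}(t)k^4$. ∎

## 6. Proof of Theorem 1

The case $\nu(X)=0$ is trivial, so normalize $\nu(X)=1$. Let $X'$ be the hashed network of Lemma 5.

### Levels

Put
$$L=\min\{\lceil\log_2(3/\varepsilon)\rceil,\ d\log_2b\}.$$
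Let $k_0$ be the least power of two that is at least $50t^2bd$. Note that $k_0\ge4dp$. For $0\le\ell\le L$, let $Y_\ell$ be the estimator of Proposition 9 for $X'$, with $k=2^\ell k_0$.

There is one exception. If $L=d\log_2b$, then level $L$ stores each $X'_v$ in full, using at most $b^d=2^L$ entries. In this case $Y_L$ is the average of $4^L$ samples from Lemma 7, and is unbiased for $F(X')$.

In all cases, level $\ell$ has size $O(d^3t^74^\ell)$ and decoding time $\mathrm{poly}(t)16^\ell$. By Lemma 5,
$$\mathbb E(Y_\ell-F(X'))^2\le\mathrm e\,4^{-\ell},\qquad\mathbb EF(X')^2\le\mathrm e.\tag{5}$$
Let $\Delta_0=Y_0$. For $\ell\ge1$, let $\Delta_\ell=Y_\ell-Y_{\ell-1}$, with both terms computed from the same $X'$. Then (5) gives
$$\mathbb E\Delta_\ell^2\le25\cdot4^{-\ell}.$$

### Averaging

Draw all bucket functions once, for the edges and for every level, and call this collection $\omega$. Let $N_\ell$ be the least power of two that is at least $50(L+1)4^{-\ell}\varepsilon^{-2}$. The latter quantity exceeds 1, because $4^L\le36/\varepsilon^2$.

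Group $\ell$ consists of $N_\ell$ replicas $\Delta_{\ell,j}$ of $\Delta_\ell$. All replicas use the bucket functions $\omega$. Each has its own sign functions, including those on the edges, and its own decoder randomness. Given $\omega$, the groups are independent, and the replicas within a group are pairwise independent. Output
$$\hat F=\sum_{\ell=0}^L\frac1{N_\ell}\sum_j\Delta_{\ell,j}.$$
The conditional means telescope, so $\mathbb E[\hat F\mid\omega]=\mathbb E[Y_L\mid\omega]$. Therefore
$$\mathbb E(\hat F-F(X))^2\le\mathbb E\big(\mathbb E[Y_L\mid\omega]-F(X)\big)^2+\sum_\ell\frac{\mathbb E\Delta_\ell^2}{N_\ell}.$$
The sum is at most $\varepsilon^2/2$. By Lemma 5, $F(X)=\mathbb E[F(X')\mid\omega]$. So the first term is zero in the exceptional case. Otherwise, Jensen's inequality and (5) bound it by $\mathrm e\,4^{-L}\le\varepsilon^2/2$. This proves the error bound.

The size is
$$\sum_\ell N_\ell\cdot O(d^3t^74^\ell)=O(d^3t^7L^2/\varepsilon^2).$$
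The decoding time is $\sum_\ell N_\ell\,\mathrm{poly}(t)16^\ell\le\mathrm{poly}(t)/\varepsilon^4$, using $L\le d\log_2b$.

### Updating all replicas at once

Take each sign function to be $(-1)^{g(y)}$, where $g(y)$ is the first bit of a uniformly random polynomial of degree at most three, evaluated at $y$, over a binary field containing the domain. These functions $g$ form an $\mathbb F_2$-vector space.

Fix a group, and index its $N_\ell=2^r$ replicas by $j\in\mathbb F_2^r$. For each CountSketch used in the group, draw independent $g_0,\dots,g_r$, and give replica $j$ the function $g_0+\sum_{a=1}^rj_ag_a$. Distinct vectors $(1,j)$ and $(1,j')$ are linearly independent. Hence the complete sign collections of any two replicas are independent, as required.

Each replica stores $O(d)$ vectors per vertex. Each vector is the image of $X_v$ under a composition of $O(d)$ CountSketches acting on various modes. Fix one such composition. It sends an input coordinate $x$ to a single cell $\beta(x)$. This cell, and all arguments passed to sign functions along the way, depend only on $x$ and $\omega$. The sign in replica $j$ therefore has the form
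$$(-1)^{\chi_0(x)+\langle j,\chi(x)\rangle},\qquad\chi_0(x)\in\mathbb F_2,\quad\chi(x)\in\mathbb F_2^r.$$
The values $\beta(x),\chi_0(x),\chi(x)$ take $O(d(r+1))$ hash evaluations to compute.

In place of the replicas, store a table $Z$ of the same total size. To add $a$ to coordinate $x$, add $(-1)^{\chi_0(x)}a$ to $Z[\beta(x),\chi(x)]$. Cell $\beta$ of replica $j$ is
$$\sum_{z\in\mathbb F_2^r}(-1)^{\langle j,z\rangle}Z[\beta,z].$$
The decoder recovers all replicas by fast Walsh–Hadamard transforms, within the stated time.

There are $O(dL)$ tables per vertex, and $L,r=O(\log(1/\varepsilon))$. This gives the update bound. Each group uses $O(t+\sum_vd_v^2)=O(td)$ CountSketches, and each hash function has a seed of $O(\log(nt/\varepsilon))$ bits. This gives the seed bound. ∎

## 7. Multilinear decoders need exponential size

The proof writes a multilinear estimator as a random matrix $Z$. Accuracy forces $Z$ to have a large trace, and bounded variance forces its typical partial trace to be small. We show that these two properties are incompatible when the sketches are small.

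### An inequality for random cuts

For $\psi\in(\mathbb C^2)^{\otimes q}$ and $J\subseteq[q]$, let $\psi_J$ be the matrix with row modes $J$ and the remaining modes as columns. Let $w(\psi)$ be the maximum of $|\langle x,\psi\rangle|$ over unit product vectors $x=x_1\otimes\cdots\otimes x_q$. Clearly $w(\psi)\le\|\psi_J\|_{\rm op}$ for every $J$.

**Lemma 10.** For every $\alpha\in(0,1)$ there is $\gamma\in(0,1)$ such that the following holds for all $q\ge0$. If $\|\psi\|\le1$ and $w(\psi)\le\mathrm e^{-\alpha q}$, then for uniformly random $J\subseteq[q]$,
$$\mathbb E_J\log\|\psi_J\|_{\rm op}\le-\gamma q.$$

The quantity $\pi$ below is the acceptance probability of the product test, and identity (7) is due to Harrow and Montanaro [14]. Induction on the first factor was used for this test by Soleimanifar and Wright [15]. Their bounds are independent of the local dimension. We need a bound for qubits that decays exponentially in $q$.

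*Proof.* A uniformly random unit vector $u\in\mathbb C^2$ satisfies
$$\mathbb E(uu^*)^{\otimes2}=(I+\mathrm{SWAP})/6.\tag{6}$$
For a product $x$ of independent such vectors, it follows that
$$\pi(\psi):=3^q\,\mathbb E_x|\langle x,\psi\rangle|^4=\mathbb E_J\operatorname{tr}\big[(\psi_J\psi_J^*)^2\big]\ge\mathbb E_J\|\psi_J\|_{\rm op}^4.\tag{7}$$

Set $\lambda_0=\alpha^2/4$. Choose $\theta\in(0,1/2]$ with $\lambda_0^{-2\theta}(1-\lambda_0/2)\le1$. We prove by induction on $q$ that, for all $\psi$,
$$\pi(\psi)\le\mathrm e^{2\alpha\theta q}\,w(\psi)^{4\theta}\,\|\psi\|^{4-4\theta}.\tag{8}$$
For $q=0$ this is an equality.

For the inductive step, normalize $\|\psi\|=1$. For a unit vector $u\in\mathbb C^2$, put $\psi^u=(u^*\otimes I)\psi$. Since $w(\psi^u)\le w(\psi)$, induction gives
$$\pi(\psi^u)\le\Gamma\|\psi^u\|^{4-4\theta},\qquad\Gamma=\mathrm e^{2\alpha\theta(q-1)}w(\psi)^{4\theta}.$$
Let $\lambda\le1/2$ and $1-\lambda$ be the eigenvalues of $\psi_{\{1\}}\psi_{\{1\}}^*$, with orthonormal eigenvectors $u_0,u_1$.

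*Case $\lambda>\lambda_0$.* For random $u$, the variable $y=\|\psi^u\|^2$ is uniform on $[\lambda,1-\lambda]$. Hence $3\mathbb Ey^2=1-\lambda(1-\lambda)\le1-\lambda_0/2$, and
$$\pi(\psi)=3\,\mathbb E_u\pi(\psi^u)\le3\Gamma\,\mathbb Ey^{2-2\theta}\le\Gamma\lambda_0^{-2\theta}(1-\lambda_0/2)\le\Gamma.$$

*Case $\lambda\le\lambda_0$.* Integrating over the first factor of $x$ gives
$$\pi(\psi)=3^{q-1}\,\mathbb E_{x'}\big(|\langle x',\psi^{u_0}\rangle|^2+|\langle x',\psi^{u_1}\rangle|^2\big)^2.$$
By Minkowski's inequality,
$$\sqrt{\pi(\psi)}\le\sqrt{\pi(\psi^{u_0})}+\sqrt{\pi(\psi^{u_1})}\le\sqrt\Gamma\,\big(\lambda^{1-\theta}+(1-\lambda)^{1-\theta}\big).$$
The last factor is convex in $\theta$. It equals $1$ at $\theta=0$ and is at most $1+\sqrt\lambda$ at $\theta=1/2$. So it is at most $1+2\theta\sqrt\lambda\le\mathrm e^{\alpha\theta}$.

This proves (8). Under the hypotheses of the lemma, $\pi(\psi)\le\mathrm e^{-2\alpha\theta q}$. Now (7) and Jensen's inequality give the claim with $\gamma=\alpha\theta/2$. ∎

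### Proof of Theorem 2

Fix $\alpha=1/20$, and take $\gamma$ from Lemma 10.

Choose a partition $V_1,V_2$ of the vertices whose set $E'$ of crossing edges has size $s\ge t/2$. Restrict the inputs to index $1$ on the other edges, and to indices $1,2$ on $E'$. This gives a multilinear sketch of size $m$, with the same guarantee, for the bipartite network. Below, $\partial v$ and $d_v$ refer to this network. An isolated vertex holds a scalar.

Let $\psi=\bigotimes_{v\in V_1}X_v$ and $\phi=\bigotimes_{v\in V_2}X_v$. Both lie in $(\mathbb R^2)^{\otimes E'}$. We have $F=\psi^{\mathsf T}\phi$ and, by multilinearity, $\hat F=\psi^{\mathsf T}Z\phi$ for a random real $2^s\times2^s$ matrix $Z$. For $T\subseteq E'$, let $Z_T$ be the partial trace of $Z$ over $E'\setminus T$.

**Step 1: consequences of accuracy.** The guarantee and $|F|\le\nu$ give $\|\hat F\|_{L^2}\le\frac32\nu(X)$. Standard basis inputs give $\mathbb EZ_{ii}\ge1/2$ and $\mathbb EZ_{ij}^2\le9/4$. Hence
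$$\mathbb E\operatorname{tr}Z\ge2^{s-1},\qquad\mathbb E\|Z\|\le\tfrac32\,2^s.\tag{9}$$

Let $x$ be a complex unit product vector over $E'$. Then $x^*Zx$ is the complex multilinear extension of $\hat F$, evaluated at $p$ unit tensors. Split each tensor into real and imaginary parts, whose norms sum to at most $\sqrt2$. This gives $\|x^*Zx\|_{L^2}\le\frac32\,2^{p/2}$.

For a random product vector $x$, identity (6) gives $\mathbb E_x|x^*Zx|^2=6^{-s}\sum_T\|Z_T\|^2$. So, for uniformly random $T$,
$$\mathbb E\,\mathbb E_T\|Z_T\|\le\tfrac32\,2^{p/2}\,3^{s/2}.\tag{10}$$

**Step 2: a consequence of small size.** We claim that for every outcome $Z$ and every $T$,
$$|\operatorname{tr}Z|\le(2m)^{p/2}\mathrm e^{3\alpha s/2}\|Z_T\|+(4m)^{p/2}\mathrm e^{-\alpha\gamma s}\|Z\|.\tag{11}$$

Choose an orthonormal basis $(y_{v,a})_a$ of the row space of each $\Lambda_v$. Then $Z$ is a linear combination of at most $m^p$ orthonormal matrices $\psi\phi^{\mathsf T}$, where $\psi$ and $\phi$ are tensor products of these basis vectors over $V_1$ and $V_2$. The absolute values of the coefficients sum to at most $m^{p/2}\|Z\|$.

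For $v\in V_1$, put $T_v=T\cap\partial v$ and
$$\Sigma_v=\sum_a(y_{v,a})_{T_v}(y_{v,a})_{T_v}^{\mathsf T}.$$
Its trace is at most $m$. Let $Q_v$ project onto its eigenspaces with eigenvalue greater than $\mathrm e^{-2\alpha d_v}$. Then, with $Q_v$ acting on the modes $T_v$,
$$\operatorname{rank}Q_v\le m\,\mathrm e^{2\alpha d_v},\qquad w\big((I-Q_v)y_{v,a}\big)\le\mathrm e^{-\alpha d_v}.\tag{12}$$
The second bound holds because $\|(I-Q_v)(y_{v,a})_{T_v}\|_{\rm op}\le\mathrm e^{-\alpha d_v}$.

For $B\subseteq V_1$, define a projection on the modes $T$ by
$$Q_B=\bigotimes_{v\in B}(I-Q_v)\otimes\bigotimes_{v\in V_1\setminus B}Q_v.$$
These projections are mutually orthogonal and sum to $I$. Call $B$ *light* if $\sum_{v\in B}d_v\le\alpha s$, and *heavy* otherwise. Let $Q$ be the sum of the light $Q_B$. By (12),
$$\operatorname{rank}Q\le2^p\cdot2^{\alpha s}\cdot m^p\mathrm e^{2\alpha s}\le(2m)^p\mathrm e^{3\alpha s}.$$
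Thus $|\operatorname{tr}((Q\otimes I)Z)|=|\operatorname{tr}(QZ_T)|$ is at most the first term of (11).

Now fix a heavy $B$ and one matrix $\psi\phi^{\mathsf T}$ in the expansion of $Z$. Write
$$(Q_B\otimes I)\psi=\bigotimes_{v\in V_1}\zeta_v.$$
Each $\zeta_v$ has norm at most 1. For $v\in B$, (12) gives $w(\zeta_v)\le\mathrm e^{-\alpha d_v}$.

For $J\subseteq V_2$, let $J_v$ be the set of edges from $v$ to $J$. Since the graph is simple, a uniformly random $J$ makes each $J_v$ a uniformly random subset of $\partial v$. By Lemma 10 and linearity of expectation, some $J$ satisfies
$$\prod_{v\in V_1}\|(\zeta_v)_{J_v}\|_{\rm op}\le\exp\Big(-\gamma\sum_{v\in B}d_v\Big)\le\mathrm e^{-\alpha\gamma s}.$$
The left side is the operator norm of $\bigotimes_v\zeta_v$ across the cut between the edges at $J$ and the edges at $V_2\setminus J$. The unit vector $\phi$ is a product across this cut. Hence
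$$|\phi^{\mathsf T}(Q_B\otimes I)\psi|\le\mathrm e^{-\alpha\gamma s}.$$
Summing over the at most $2^p$ heavy sets, and over the expansion of $Z$, gives the second term of (11).

**Step 3: comparison.** Average (11) over $Z$ and $T$, apply (9) and (10), and divide by $2^s$:
$$\frac12\le\frac32(4m)^{p/2}\Big[\big(\tfrac{\sqrt3}2\mathrm e^{3\alpha/2}\big)^s+\mathrm e^{-\alpha\gamma s}\Big]\le3(4m)^{p/2}\mathrm e^{-\alpha\gamma s}.$$
The last step uses $\frac{\sqrt3}2\mathrm e^{3\alpha/2}\le\mathrm e^{-\alpha}$, which holds for $\alpha=1/20$. Since $p\ge2$ and $s\ge t/2$, we obtain $m\ge\frac1{24}\exp(\alpha\gamma t/p)$. ∎

## 8. Proof of Theorem 3

We use the standard reduction from testing the variance of a Gaussian.

On the $j$th edge of the matching, give both endpoints the same vector $g_j\sim N(0,\tau I/n)$, independently for different $j$. Put the factor $e_1$ on all other modes. Then
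$$F(X)=\nu(X)=\prod_{j=1}^\mu\|g_j\|^2,$$
which tends to $\tau^\mu$ in probability as $n\to\infty$.

Compare $\tau=1$ with $\tau=\tau_1:=(1+4\varepsilon)^{1/\mu}$. We have $(1-\varepsilon)(1+4\varepsilon)\ge1+2\varepsilon$. So, for large $n$, comparing $\hat F$ with $1+3\varepsilon/2$ identifies each case with probability at least $0.6$. The two laws of the decoder's input therefore have total variation distance at least $0.2$. By Pinsker's inequality, their relative entropy is at least $0.08$.

Suppose the sketch has $m_{\rm tot}$ rows in total. For a fixed seed, it is an affine function of $(g_1,\dots,g_\mu)$ of rank at most $m_{\rm tot}$. It is thus a function of at most $m_{\rm tot}$ independent $N(0,\tau/n)$ variables. Since $\tau_1\le1+4\varepsilon/\mu$, the relative entropy is at most
$$\frac{m_{\rm tot}}2(\tau_1-1-\ln\tau_1)\le\frac{m_{\rm tot}}4(\tau_1-1)^2\le\frac{4m_{\rm tot}\varepsilon^2}{\mu^2}.$$
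Hence $m_{\rm tot}\ge\mu^2/(50\varepsilon^2)$. ∎
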